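\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newenvironment{items}{\begin{enumerate}[\rm (i)]}{\end{enumerate}}
\newenvironment{alphitems}{\begin{enumerate}[\rm (a)]}{\end{enumerate}}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\I}{\mathbb I}
\newcommand{\A}{\mathfrak A}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand{\UF}{\mathcal U}
\newcommand{\dd}{\boldsymbol d}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\rank}{\operatorname{rank}}

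\title{When can $\B(\ell^p(E))$ be amenable?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Daws and Runde proved that amenability passes from $\B(\ell^p(E))$ to $\ell^\infty(\B(\ell^p(E)))$, and Runde deduced that $\B(\ell^p(E))$ is not amenable if $E$ is an $\mathcal L^p$-space. We find the exact geometric threshold at which amenability becomes possible. For $p\in(1,\infty)$ and a Banach space $X\neq\{0\}$, there is a non-zero closed subspace $E$ of $\ell^p(X)$ with $\B(\ell^p(E))$ amenable if and only if $\ell^p(X)$ fails to have type $2-\epsilon$ or fails to have cotype $2+\epsilon$ for some $\epsilon>0$. In particular, $\ell^p$ has an infinite-dimensional closed subspace with an amenable algebra of operators precisely when $p\neq2$. We also show that, for every $\ell^p$-sum $E$ of finite-dimensional spaces, $\B(E)$ is amenable if and only if $\ell^\infty(\K(E))$ is. This equivalence fails for other reflexive spaces with the approximation property, which answers a question of Daws and Runde.
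\end{abstract}

\section*{Introduction}

B.\ E.\ Johnson asked in \cite{Joh1} whether the algebra $\B(E)$ of bounded operators on an infinite-dimensional Banach space can be amenable. For $E=\ell^2$ it is not, as a consequence of \cite{Was}. Read settled the case of $\ell^1$ in the same sense (\cite{Rea}), and Pisier (\cite{Pis2}) and Ozawa (\cite{Oza}) recast his argument in terms of expanders and property $(T)$.

Daws and Runde then proved that the amenability of $\B(\ell^p(E))$ implies that of $\ell^\infty(\B(\ell^p(E)))$ (\cite[Theorem 2.1]{DR}). This reduced the problem for $\ell^p$ to one about the algebra $\ell^\infty(\K(\ell^p))$ of bounded sequences of compact operators. Runde used the reduction to show that $\B(\ell^p(E))$ is not amenable for any $p\in(1,\infty)$ and any $\mathcal L^p$-space $E$ (\cite{Run2}). For $L^1[0,1]$, see \cite{Cho}. In the other direction, $\B(E)$ is amenable for the Argyros--Haydon space (\cite{AH}), on which every operator is scalar plus compact.

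These results suggest that $\B(\ell^p(E))$, which contains a copy of $\B(\ell^p)$, is never amenable. For reflexive $E$ with the approximation property, this is asserted in the preprint \cite{DN}. The hereditary property on which that assertion rests is false, however, as we explain at the end of Section 3.

We shall see that the answer is governed by type and cotype. Call a Banach space \emph{near-Hilbert} if it has type $s$ for all $s<2$ and cotype $t$ for all $t>2$. Our main result, Theorem \ref{main}, says that, for $p\in(1,\infty)$, the space $\ell^p(X)$ has a non-zero closed subspace $E$ with $\B(\ell^p(E))$ amenable if and only if $\ell^p(X)$ is not near-Hilbert. The same condition decides whether $\ell^\infty(\K(\ell^p(E)))$ can be amenable. There are thus examples inside every $\ell^p$ with $p\neq2$, and there are also examples inside $c_0$.

We first prove a converse to the theorem of Daws and Runde: if $E$ is an $\ell^p$-sum of finite-dimensional spaces, then $\B(E)$ is amenable if and only if $\ell^\infty(\K(E))$ is.

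Next, we construct the examples. They are modelled on W.\ B.\ Johnson's universal sums of finite-dimensional spaces (\cite{JohW}). Their approximate diagonals come from a representation of the matrix algebra on a space $\ell^r_L(\ell^2_M)$ with $r\neq 2$. The use of these mixed norms is inspired by Szankowski's subspaces without the approximation property (\cite{Sza}), where the same condition on type and cotype appears.

We then show that $\B(\ell^2(E))$ is not amenable for any near-Hilbert space $E\neq\{0\}$. The last step of the proof is Ozawa's property $(T)$ argument, in the form isolated in \cite{Run2}. In those papers it is reached through estimates for a basis. We reach it by choosing a subspace at which the growth of the Euclidean distortion stalls, so that no basis and no approximation property is needed.

Finally, we combine these results. We also answer in the negative the question, raised after \cite[Proposition 5.4]{DR}, whether the amenability of $\ell^\infty(\A)$ implies that of $\A^{**}$.

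\section{Amenable Banach algebras and their $\ell^\infty$-products}

All spaces are complex. We write $\otimes$ for the algebraic and $\hat\otimes$ for the projective tensor product. For a Banach algebra $\A$, the space $\A\hat\otimes\A$ is a bimodule through $a\cdot(x\otimes y)\cdot b=ax\otimes yb$. We set $\Delta(x\otimes y):=xy$ and $[a,\dd]:=a\cdot\dd-\dd\cdot a$. We take the characterization from \cite{Joh2} as our definition.

\begin{definition}
A Banach algebra $\A$ is \emph{$C$-amenable} if there is a net $(\dd_\alpha)_\alpha$ in $\A\hat\otimes\A$, bounded by $C$, such that $[a,\dd_\alpha]\to0$ and $a\Delta\dd_\alpha\to a$ for all $a\in\A$. Such a net is called an \emph{approximate diagonal}. We call $\A$ \emph{amenable} if it is $C$-amenable for some $C$.
\end{definition}

An amenable algebra has a bounded approximate identity. Amenability passes to quotients and to closed ideals with a bounded approximate identity (\cite[Section 2.3]{Run1}). In particular, if the algebra $\ell^\infty(\I,\A)$ of bounded families is amenable for each index set $\I$, then every ultrapower $(\A)_\UF$ is amenable, i.e., $\A$ is \emph{ultra-amenable} in the sense of \cite{Daw}.

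By an \emph{$(m,c)$-tensor} we mean a tensor $\frac1m\sum_{l=1}^m x_l\otimes y_l$ with $\|x_l\|\le1$ and $\|y_l\|\le c$ for all $l$. The following is a variant of \cite[Lemma 3.3]{DR} in which the lengths of the commutators are controlled as well.

\begin{lemma}\label{product}
Let $\A$ be a Banach algebra. Suppose that, for all $k\in\N$ and $\epsilon>0$, there is $m\in\N$ with the following property: for any $a_1,\dots,a_k$ in the unit ball of $\A$, there is an $(m,1+\epsilon)$-tensor $\dd$ such that $\|a_j\Delta\dd-a_j\|\le\epsilon$ and $[a_j,\dd]$ is an $(m,\epsilon)$-tensor for all $j$. Then $\ell^\infty(\I,\A)$ is $1$-amenable for every index set $\I$.
\end{lemma}

\begin{proof}
Let $a_1,\dots,a_k$ lie in the unit ball of $\ell^\infty(\I,\A)$. Apply the hypothesis in each coordinate and assemble the factors into bounded families. This gives an $(m,1+\epsilon)$-tensor $\dd$ and $(m,\epsilon)$-tensors $\boldsymbol r_j$ over $\ell^\infty(\I,\A)$ with $\|a_j\Delta\dd-a_j\|\le\epsilon$. Fix $j$, and write $[a_j,\dd]-\boldsymbol r_j=\sum_{l=1}^M x_l\otimes y_l$. This tensor need not vanish, but $\sum_l x_l(i)\otimes y_l(i)=0$ for each $i\in\I$.

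Let $(c_{ln}(i))_{l,n}$ be the orthogonal projection of $\C^M$ onto $\{(\psi(y_l(i)))_l:\psi\in\A^*\}$. Then $c_{ln}\in\ell^\infty(\I)$, $y_l=\sum_n c_{ln}y_n$, and $\sum_l c_{ln}x_l=0$. Hence
\begin{equation}\label{balanced}
[a_j,\dd]-\boldsymbol r_j=\sum_{l,n}(x_l\otimes c_{ln}y_n-c_{ln}x_l\otimes y_n).
\end{equation}
For a finite partition $\mathcal P$ of $\I$, set $\Pi(x\otimes y):=\sum_{A\in\mathcal P}1_Ax\otimes1_Ay$. Averaging over choices of signs on the cells shows that $\Pi$ is a contraction. It is a bimodule map with $\Delta\Pi=\Delta$, and it annihilates $x\otimes cy-cx\otimes y$ if $c$ is constant on each cell.

Approximating the finitely many functions $c_{ln}$ uniformly by simple functions, we find $\mathcal P$ such that the image of (\ref{balanced}) under $\Pi$ has norm at most $\epsilon$ for every $j$. Then $\|[a_j,\Pi\dd]\|\le2\epsilon$, and the tensors $(1+\epsilon)^{-1}\Pi\dd$ form an approximate diagonal.
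\end{proof}

\section{Amenability of $\B(E)$ and $\ell^\infty(\K(E))$}

From now on, $p\in\{0\}\cup(1,\infty)$, and \emph{for $p=0$ we read $\ell^p$ as $c_0$}. Conjugate exponents are denoted by a prime. We use \cite[Theorem 2.1]{DR} in the following form, valid for every Banach space $E$:
\begin{equation}\label{DR}
\B(\ell^p(E))\text{ is amenable}\quad\Longleftrightarrow\quad\ell^\infty(\B(\ell^p(E)))\text{ is amenable}.
\end{equation}

In the rest of this section, $E=\text{$\ell^p$-}\bigoplus_{n=1}^\infty F_n$ with $0<\dim F_n<\infty$, and $P_n$ is the projection onto the first $n$ summands. Both $P_n$ and $P_n^*$ converge strongly to the identity. Thus $(P_n)_n$ is an approximate identity for $\K(E)$, and $\ell^\infty(\K(E))$ has a bounded approximate identity, too.

Our first lemma is in the spirit of the factorization results of \cite{BG}.

\begin{lemma}\label{selfsim}
If $\K(E)$ is amenable, then $E\cong\ell^p(E)$.
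\end{lemma}

\begin{proof}
Let $(\dd_\alpha)_\alpha$ be an approximate diagonal bounded by $C$. For $\dd_\alpha=\sum_l x_l\otimes y_l$ and $T\in\B(E)$, put $\Phi_\alpha(T):=\sum_l x_lTy_l$.

Fix $m\in\N$. Along a subnet, $P_N\Phi_\alpha(P_m)P_N$ converges for every $N$. The limit commutes with $\B(P_NE)$, so it equals $\mu P_N$, where the scalar $\mu$ does not depend on $N$. Taking traces gives $|\mu|\rank P_N\le C\rank P_m$ for all $N$. Therefore $\mu=0$, and $P_n\Phi_\alpha(\id_E-P_m)P_n\to P_n$ along the subnet for each $n$.

Fix $F:=P_nE$. Let $\Omega_m$ be the closure of the set of operators on $F$ that factor through $(\id_E-P_m)E$ as a product of two contractions. These sets are compact and decreasing, and we have just shown that $\id_F\in C\conv\Omega_m$. By Carath\'eodory's theorem and compactness, $\id_F\in C\conv\Omega$, where $\Omega:=\bigcap_m\Omega_m$.

The set $\Omega$ is convex. Indeed, any two of its elements can be approximated by contractive factorizations $x_1y_1$ and $x_2y_2$ through disjoint finite blocks of summands, as far out as we wish. If $s_1,s_2\ge0$ and $s_1+s_2=1$, then the operators $s_i^{1/p}y_i$ and $s_i^{1/p'}x_i$ give a contractive factorization of $s_1x_1y_1+s_2x_2y_2$ through the union of the blocks. For $p=0$, use $y_i$ and $s_ix_i$ instead.

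Hence $\id_F\in C\Omega$, so $\id_F$ factors with constant $2C$ through finite blocks arbitrarily far out. Choosing disjoint blocks for the countably many finite-dimensional summands of $\ell^p(E)$, we obtain $E\cong\ell^p(E)\oplus G$ for some $G$. Consequently,
\[
E\cong\ell^p(E)\oplus\ell^p(E)\oplus G\cong\ell^p(E)\oplus E\cong\ell^p(E).\qedhere
\]
\end{proof}

The next lemma adapts Arveson's use of quasicentral approximate units (\cite{Arv}). We let $\ell^\infty(\K(E))$ act diagonally on $\ell^p(E)$.

\begin{lemma}\label{diagonalize}
Let $a_1,\dots,a_k\in\B(E)$ be contractions, and let $\epsilon>0$. Then there are contractions $U\colon E\to\ell^p(E)$, $V\colon\ell^p(E)\to E$, and $b_1,\dots,b_k\in\ell^\infty(\K(E))$ such that $VU=\id_E$ and
\[
\|Ua_j-b_jU\|\le\epsilon\quad\text{and}\quad\|a_jV-Vb_j\|\le\epsilon\qquad(j=1,\dots,k).
\]
\end{lemma}

\begin{proof}
As in \cite{Kal}, identify $T\in\K(E)$ isometrically with the continuous function $\langle x^{**},T^*x^*\rangle$ on the product of the weak$^*$ compact unit balls of $E^{**}$ and $E^*$. Since $[a_j,P_n]^*\to0$ strongly, dominated convergence shows that $([a_j,P_n])_{j=1}^k\to0$ weakly in $\K(E)^k$.

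By Mazur's theorem, there are $N_1<N_2<\cdots$ and $h_i\in\conv\{P_n:N_i\le n<N_{i+1}\}$ such that the numbers $\max_j\|[a_j,h_i]\|$ lie below any prescribed positive sequence. Put $h_{-1}=h_0:=0$ and $f_i:=h_i-h_{i-1}$. We regard these operators as finitely supported elements of $\ell^\infty$, which acts contractively on $E$ by multiplication. Then $f_i\ge0$ and $\sum_i f_i=1$ pointwise. Set
\[
u_i:=f_i^{1/p},\quad v_i:=f_i^{1/p'}\quad(p\neq0),\qquad\qquad u_i:=h_{i+1}-h_{i-2},\quad v_i:=f_i\quad(p=0).
\]
In both cases $u_iv_i=f_i$. The functions $s^{1/p}$ and $s^{1/p'}$ are uniform limits of polynomials on $[0,1]$, so we can choose the $h_i$ such that
\[
\sum_i\|[a_j,u_i]\|\le\epsilon\quad\text{and}\quad\sum_i\|[a_j,v_i]\|\le\epsilon\qquad(j=1,\dots,k).
\]

Define $Ux:=(u_ix)_i$ and $V(x_i)_i:=\sum_i v_ix_i$. Then $U$ is a contraction, $V$ is a contraction by H\"older's inequality in each summand, and $VU=\id_E$. Choose $n_i$ with $P_{n_i}u_i=u_i$ and $P_{n_i}v_i=v_i$, and let $b_j:=(P_{n_i}a_jP_{n_i})_i$. The entries of $Ua_j-b_jU$ are $P_{n_i}[u_i,a_j]$, and those of $a_jV-Vb_j$ are $[a_j,v_i]P_{n_i}$. The estimates follow.
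\end{proof}

\begin{theorem}\label{converse}
The following are equivalent for an infinite-dimensional $\ell^p$-sum $E$ of finite-dimensional spaces:
\begin{items}
\item $\B(E)$ is amenable;
\item $\ell^\infty(\B(E))$ is amenable;
\item $\ell^\infty(\K(E))$ is amenable.
\end{items}
Moreover, if $\I$ is infinite, $\ell^\infty(\I,\K(E))$ is $C$-amenable, and $J\colon\ell^p(E)\to E$ is an isomorphism, then $\ell^\infty(\I,\B(E))$ is $C\|J\|\|J^{-1}\|$-amenable.
\end{theorem}

\begin{proof}
Each of the three conditions implies that $\K(E)$ is amenable, and hence that $E\cong\ell^p(E)$ by Lemma \ref{selfsim}. So (i) and (ii) are equivalent by (\ref{DR}), and (ii) implies (iii) by passing to an ideal. It remains to prove the last assertion.

Put $\lambda:=\|J\|\|J^{-1}\|$. The algebra $\A:=\ell^\infty(\I,\ell^\infty(\K(E)))$ is isometrically isomorphic to $\ell^\infty(\I,\K(E))$. Let $a_1,\dots,a_k$ lie in the unit ball of $\ell^\infty(\I,\B(E))$, and let $\epsilon>0$. Applying Lemma \ref{diagonalize} in each coordinate, we get families $U$ and $V$ and elements $b_j\in\A$. Choose $\dd\in\A\hat\otimes\A$ with $\|\dd\|\le C$, $\|[b_j,\dd]\|\le\epsilon$, and $\|b_j\Delta\dd-b_j\|\le\epsilon$.

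Let $\dd'$ be the image of $\dd$ under $x\otimes y\mapsto VxJ^{-1}\otimes JyU$. Then $\|\dd'\|\le\lambda C$ and $\|[a_j,\dd']\|\le\lambda(2C+1)\epsilon$. Furthermore,
\[
a_j\Delta\dd'-a_j=(a_jV-Vb_j)(\Delta\dd)U+V(b_j\Delta\dd-b_j)U+(Vb_j-a_jV)U
\]
has norm at most $(C+2)\epsilon$.
\end{proof}

\section{Ultra-amenability for subspaces of $\ell^p(L^r)$}

We write $L^r$ for $L^r[0,1]$ and $\tau$ for the normalized trace on the matrix algebra $M_n$. The construction starts from a basis of approximate eigenvectors for all of $M_n$. The homomorphism in the following lemma has large norm, but that norm will play no part.

\begin{lemma}\label{eigen}
Let $r\in[1,\infty)\setminus\{2\}$, $n\in\N$, and $\delta>0$. Then there are a finite-dimensional subspace $Z$ of $L^r$, a unital homomorphism $\rho\colon M_n\to\B(Z)$, and a basis $z_1,\dots,z_m$ of $Z$ with dual basis $z_1^*,\dots,z_m^*$ such that $\|z_t\|=\|z_t^*\|=1$ and
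\[
\|\rho(b)z_t-\tau(b)z_t\|\le\delta\|b\|\qquad(b\in M_n,\ t=1,\dots,m).
\]
\end{lemma}

\begin{proof}
Let $\Lambda:=(\Z/n\Z)^2$, and let $(w_g)_{g\in\Lambda}$ be the Weyl matrices, i.e., the products of powers of the clock and shift matrices. They are unitary and form an orthonormal basis of $M_n$ with respect to $\tau$. Also, $w_0=1$, and $w_gw_h$ is a scalar multiple of $w_{g+h}$.

For $L\in\N$, consider the Hilbert space
\[
Z:=\C^n\otimes\bigotimes_{h\in\Lambda}\C^L.
\]
Let $\lambda_g$ permute the factors $\C^L$ by translation by $g$. Then $\rho(w_g):=w_g\otimes\lambda_g$ extends linearly to a unital homomorphism.

Now renorm $Z$ as $\ell^r_L(H)$, where $\ell^r_L$ is the factor indexed by $0\in\Lambda$ and $H$ is the Hilbert tensor product of all the other factors. Complex Gaussian variables embed $H$ isometrically into $L^r$, so $Z$ embeds isometrically into $\ell^r_L(L^r)=L^r$. If $z=\xi\otimes\bigotimes_h\eta_h$ is a tensor product of Euclidean unit vectors, then $\|z\|=\|\eta_0\|_r$, and the inner product with $z$ is a functional of norm $\|\eta_0\|_{r'}$.

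Consider two orthonormal bases of $\C^L$: the standard basis and the normalized characters of $\Z/L\Z$. Their vectors have $\ell^r$-norm $1$ and $L^{1/r-1/2}$, respectively, and all of them satisfy $\|\eta\|_r\|\eta\|_{r'}=1$. Let $B_0$ be the basis with the larger $\ell^r$-norms, and let $B_1$ be the other one.

The tensors $\xi\otimes\bigotimes_h\eta_h$ with $\xi$ in the standard basis of $\C^n$, $\eta_0\in B_0$, and $\eta_h\in B_1$ for $h\neq0$ form an orthonormal basis. Normalize them in the new norm to obtain $z_1,\dots,z_m$. The dual basis then consists of functionals of norm one.

For $g\neq0$, the operator $\rho(w_g)$ moves a vector of $B_1$ into position $0$. Therefore $\|\rho(w_g)z_t\|=L^{-|1/r-1/2|}$. Since $b-\tau(b)1=\sum_{g\neq0}\tau(bw_g^*)w_g$, it suffices to choose $L$ with $n^2L^{-|1/r-1/2|}\le\delta$.
\end{proof}

\begin{lemma}\label{twist}
Let $k\in\N$ and $\epsilon>0$, and let $Z$ and $m$ be given by Lemma \emph{\ref{eigen}} for $n=k+1$ and $\delta=\epsilon/n^2$. Let $F$ be a finite-dimensional space, and let $Z\otimes F$ carry a norm such that
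\begin{equation}\label{cross}
\|z\otimes f\|\le\|z\|\|f\|\quad\text{and}\quad\|z^*\otimes\id_F\|\le\|z^*\|\qquad(z\in Z,\ z^*\in Z^*,\ f\in F).
\end{equation}
Then, for any contractions $a_1,\dots,a_k\in\B(F)$, there are a subspace $G$ of $Z\otimes F$ and operators $x_t\colon G\to F$ and $y_t,s_{j,t}\colon F\to G$ with $\|x_t\|\le1$, $\|y_t\|\le1+\epsilon$, and $\|s_{j,t}\|\le2\epsilon$ such that $\frac1m\sum_{t=1}^m x_ty_t=\id_F$ and
\begin{equation}\label{comm}
\sum_{t=1}^m(a_jx_t\otimes y_t-x_t\otimes y_ta_j)=\sum_{t=1}^m x_t\otimes s_{j,t}\qquad(j=1,\dots,k).
\end{equation}
\end{lemma}

\begin{proof}
Put $a_0:=\id_F$, and let $\rho_{ij}$, for $0\le i,j\le k$, be the images of the matrix units under $\rho$. Let $G$ be the range of
\[
R:=\sum_{i=0}^k\rho_{i0}\otimes a_i.
\]
For $z^*\in Z^*$ and $z\in Z$, define $x(z^*):=(z^*\otimes\id_F)|_G$ and $y(z)f:=nR(z\otimes f)$. Set
\[
x_t:=x(z_t^*),\qquad y_t:=y(z_t),\qquad s_{j,t}:=y(\rho_{0j}z_t)-y(z_t)a_j.
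\]
By the uniqueness of the trace on $M_n$, we have $\Tr\rho(b)=m\tau(b)$. Hence
\[
\frac1m\sum_t x_ty_t=\frac nm\sum_i(\Tr\rho_{i0})a_i=\id_F.
\]

Both $(\rho_{0j}\otimes\id_F)R$ and $(\rho_{00}\otimes a_j)R$ equal $\rho_{00}\otimes a_j$. Since $G$ is the range of $R$, this gives $x(z^*\rho_{0j})=a_jx(z^*\rho_{00})$. We also have $y(\rho_{00}z)=y(z)$, and $\sum_t z_t^*T\otimes z_t=\sum_t z_t^*\otimes Tz_t$ for every $T\in\B(Z)$. It follows that
\begin{align*}
\sum_t a_jx(z_t^*)\otimes y(z_t)&=\sum_t a_jx(z_t^*\rho_{00})\otimes y(z_t)\\
&=\sum_t x(z_t^*\rho_{0j})\otimes y(z_t)=\sum_t x(z_t^*)\otimes y(\rho_{0j}z_t),
\end{align*}
which proves (\ref{comm}).

Finally, $y(\rho_{0j}z_t)f=n\sum_i\rho_{ij}z_t\otimes a_if$. The vector $\rho_{ij}z_t$ is within $\delta$ of $z_t/n$ if $i=j$, and within $\delta$ of $0$ otherwise. Thus
\[
\|y(\rho_{0j}z_t)f-z_t\otimes a_jf\|\le\epsilon\|f\|\qquad(f\in F,\ j=0,\dots,k).
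\]
For $j=0$, this says that $\|y_tf-z_t\otimes f\|\le\epsilon\|f\|$. The bounds for $y_t$ and $s_{j,t}$ follow, and the bound for $x_t$ is part of (\ref{cross}).
\end{proof}

For $r\in[1,\infty)$, choose a sequence $(F_n)_{n=1}^\infty$ of non-zero finite-dimensional subspaces of $\ell^p(L^r)$ which is dense among all such subspaces for the Banach--Mazur distance, and in which every term occurs infinitely often. Define
\[
E_{p,r}:=\text{$\ell^p$-}\bigoplus_{n=1}^\infty F_n.
\]
This space is isometric to $\ell^p(E_{p,r})$ and to a subspace of $\ell^p(L^r)$.

\begin{theorem}\label{examples}
Let $r\in[1,\infty)\setminus\{2\}$. Then $\ell^\infty(\I,\K(E_{p,r}))$ and $\ell^\infty(\I,\B(E_{p,r}))$ are $1$-amenable for every index set $\I$.
\end{theorem}

\begin{proof}
Write $E:=E_{p,r}$. By Theorem \ref{converse}, and by passing to quotients for finite $\I$, it is enough to verify the hypothesis of Lemma \ref{product} for $\K(E)$. Fix $k\in\N$ and $\epsilon\in(0,1)$, and take $Z$ and $m$ as in Lemma \ref{twist}.

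Let $a_1,\dots,a_k\in\K(E)$ be contractions. Choose $P=P_N$ such that $a_j':=Pa_jP$ satisfies $\|a_j-a_j'\|\le\epsilon$ for all $j$, and regard $F:=PE$ as a subspace of $\ell^p(L^r)$. Identify $z\otimes(f_i)_i\in Z\otimes F$ with the sequence of functions $(z(s)f_i(s'))_i$. This makes $Z\otimes F$ a subspace of $\ell^p(L^r([0,1]^2))$, which is isometric to $\ell^p(L^r)$. The first condition in (\ref{cross}) is clear. The second follows from H\"older's inequality after extending $z^*$ to an element of $L^{r'}$ of the same norm.

Apply Lemma \ref{twist} to the operators $a_j'|_F$. The resulting space $G$ is isometric to a subspace of $\ell^p(L^r)$. By the choice of $(F_n)_n$, there are $A\colon G\to E$ and $B\colon E\to G$ with $BA=\id_G$, $\|B\|\le1$, and $\|A\|\le1+\epsilon$. Then
\[
\dd:=\frac1m\sum_{t=1}^m x_tB\otimes Ay_tP\in\K(E)\otimes\K(E)
\]
is an $(m,(1+\epsilon)^2)$-tensor, and hence a $(3m,1+3\epsilon)$-tensor. We have $\Delta\dd=P$, so that $\|a_j\Delta\dd-a_j\|\le2\epsilon$. By (\ref{comm}),
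\[
[a_j,\dd]=\frac1m\sum_{t=1}^m x_tB\otimes As_{j,t}P+(a_j-a_j')\cdot\dd-\dd\cdot(a_j-a_j').
\]
This is a sum of three $(m,4\epsilon)$-tensors, and thus a $(3m,12\epsilon)$-tensor. As $m$ does not depend on $a_1,\dots,a_k$ and $\epsilon$ is arbitrary, Lemma \ref{product} applies.
\end{proof}

\begin{remark}
Theorem \ref{examples} contradicts \cite[Corollary 3.4]{DN}, which claims that $\B(E)$ is not amenable if $E$ is reflexive, has the approximation property, and is isomorphic to its square. That claim is derived from \cite[Corollary 2.6]{DN}, according to which, for Arens regular $\A$, amenability passes from $\A^{**}$ to every closed subalgebra $\mathfrak B$ containing $\A$ as an ideal.

The latter statement fails already for $\A=c_0$. Embed the disc algebra into $\ell^\infty$ by evaluation along a dense sequence in the circle, and let $\mathfrak B$ be the sum of its image and $c_0$. Then $\mathfrak B$ is closed and $\mathfrak B/c_0$ is the disc algebra, so $\mathfrak B$ is not amenable, although $\ell^\infty$ is. In the proof in \cite{DN}, multiplication maps the proposed virtual diagonal into the ideal $\A^{\perp\perp}$ of $\mathfrak B^{**}$, so its image cannot act as an identity on elements of $\mathfrak B\setminus\A$.
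\end{remark}

\section{Non-amenability criteria for $\B(\ell^p(E))$}

The group $\Gamma:=\mathrm{SL}(3,\Z)\ltimes\Z^3$ has property $(T)$ (\cite[Example 1.7.4]{BHV}). So there are a finite set $\Sigma\subset\Gamma$ and $\kappa>0$ such that, in every unitary representation of $\Gamma$, each vector $\xi$ is within $\kappa^{-1}\max_{g\in\Sigma}\|g\xi-\xi\|$ of an invariant vector. We denote the trace norm by $\|\cdot\|_1$ and the Hilbert--Schmidt norm by $\|\cdot\|_2$. The following is a version of Ozawa's lemma (\cite{Oza}, \cite[Section 2]{Run2}).

\begin{lemma}\label{gap}
Let $\pi$ be an irreducible unitary representation of $\Gamma$ on $\C^N$, let $H$ be a finite-dimensional Hilbert space, and let $T\in\B(\C^N\otimes H)$ have rank at most $N/2$. Then
\[
\|T\|_1\le16\kappa^{-4}\max_{g\in\Sigma}\|[T,\pi(g)\otimes\id_H]\|_1.
\]
\end{lemma}

\begin{proof}
Assume that $\|T\|_1=1$, and let $\eta$ be the maximum on the right. A subscript $g$ will denote conjugation by $\pi(g)\otimes\id_H$. Put $R:=|T|^{1/2}$. We use the Powers--St{\o}rmer inequality (\cite[Lemma 4.1]{PS}), followed by the inequality $\||A|-|B|\|_1^2\le2\|A+B\|_1\|A-B\|_1$ (\cite[Theorem X.2.1]{Bha}), to get
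\[
\|R-R_g\|_2^2\le\||T|-|T_g|\|_1\le2\eta^{1/2}\qquad(g\in\Sigma).
\]
We have $\|R\|_2=1$ and $\|R\|_1\le(N/2)^{1/2}$. An invariant operator $S$ has the form $1\otimes S'$, so $\|S\|\le N^{-1/2}\|S\|_2$ and $|\Tr RS^*|\le2^{-1/2}\|S\|_2$. The Hilbert--Schmidt distance from $R$ to the invariant operators is therefore at least $2^{-1/2}$. Hence $\kappa^2/2\le2\eta^{1/2}$.
\end{proof}

Let $q_\nu$ be the $\nu$-th prime, and set $N_\nu:=q_\nu^3-1$. Index the coordinates of $\C^{N_\nu}$ by the non-trivial characters of $(\Z/q_\nu\Z)^3$. Let $\pi_\nu$ be the representation of $\Gamma$ in which $\Z^3$ acts diagonally through these characters and $\mathrm{SL}(3,\Z)$ permutes them. It is irreducible, because the characters are distinct and are permuted transitively.

Let $E\neq\{0\}$ be a Banach space, and put $Y:=\ell^p(E)$. For each $\nu$, identify $Y$ isometrically with the $\ell^p$-sum of $N=N_\nu$ copies of itself, and let $J_\alpha,Q_\alpha\in\B(Y)$, for $\alpha=1,\dots,N$, be the coordinate embeddings and coordinate maps. Each $\pi_\nu(g)$ is a permutation matrix times a diagonal unitary, so
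\[
W_g:=\sum_{\alpha,\beta=1}^N\pi_\nu(g)_{\beta\alpha}J_\alpha Q_\beta\qquad(g\in\Gamma)
\]
is an isometry of $Y$. We suppress the dependence of these operators on $\nu$.

\begin{lemma}\label{extract}
Suppose that $(\A)_\UF$ is amenable for a non-zero closed ideal $\A$ of $\B(Y)$ and a free ultrafilter $\UF$ over $\N$. Let $(F_\nu)_{\nu=1}^\infty$ be finite-dimensional subspaces of $Y$, and let $\epsilon>0$. Then there are $\nu,m\in\N$ with $m(|\Sigma|+1)\le N_\nu/2$ and $\dd=\sum_{l=1}^m x_l\otimes y_l\in\B(Y)\otimes\B(Y)$ such that:
\begin{alphitems}
\item for $g\in\Sigma$, we can write $[W_g,\dd]=\sum_{l=1}^m s_{g,l}\otimes t_{g,l}$ with $\sum_l\|s_{g,l}\|\|t_{g,l}\|\le\epsilon$;
\item $\|Q_\alpha(\Delta\dd)J_\alpha f-f\|\le\epsilon\|f\|$ for $f\in F_\nu$ and $\alpha=1,\dots,N_\nu$.
\end{alphitems}
\end{lemma}

\begin{proof}
The ideal $\A$ contains all finite rank operators. For each $\nu$, apply a bounded approximate identity of $(\A)_\UF$ to the constant sequence given by a projection onto $F_\nu$. This yields a bounded sequence $(u_\nu)_\nu$ in $\A$ with $\|(u_\nu-\id_Y)|_{F_\nu}\|\le\epsilon/2$. The operator $e_\nu:=\sum_\alpha J_\alpha u_\nu Q_\alpha\in\A$ has the same norm as $u_\nu$ and commutes with the operators $W_g$ belonging to $\nu$.

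Let $e\in(\A)_\UF$ and $w_g\in(\B(Y))_\UF$ be the classes of these sequences. Choose an algebraic tensor $\dd_0$ over $(\A)_\UF$ with
\[
\|[e,\dd_0]\|<\epsilon/4,\qquad\|[w_ge,\dd_0]\|<\epsilon/4\quad(g\in\Sigma),\qquad\|e\Delta\dd_0-e\|<\epsilon/2.
\]
Then $[w_g,e\cdot\dd_0]=[w_ge,\dd_0]-[e,\dd_0]\cdot w_g$ is a finite sum of elementary tensors whose norms add up to less than $\epsilon/2$.

Lift the factors in these sums and in $e\cdot\dd_0$ to bounded sequences. Let $\mathcal N$ be the space of sequences tending to zero along $\UF$. On algebraic tensors, the kernel of the quotient map is $\mathcal N\otimes\ell^\infty(\B(Y))+\ell^\infty(\B(Y))\otimes\mathcal N$. So the lifted identities become exact after we add finitely many elementary tensors with a factor in $\mathcal N$.

Now evaluate both factors at $\nu$. For all $\nu$ in some member of $\UF$, we obtain (a) and $\|\Delta\dd-e_\nu\|\le\epsilon/2$, which gives (b). The number $m$ does not depend on $\nu$. Since $\UF$ is free, we can take $N_\nu$ as large as required.
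\end{proof}

Write $d(F)$ for the Banach--Mazur distance of a finite-dimensional space $F$ from the Hilbert space of the same dimension. We need the following facts.
\begin{itemize}
\item Type $s\le2$ and cotype $t\ge2$ pass from $E$ to $\ell^2(E)$ (\cite[Chapter 11]{DJT}).
\item If $Y$ has type $s$ and cotype $t$, then there is $C$ such that $d(F)\le C(\dim F)^{1/s-1/t}$ for all non-zero finite-dimensional subspaces $F$ of $Y$ (\cite{KRT}).
\item By the Lindenstrauss--Pe{\l}czy\'nski criterion (\cite[Theorem 2.4]{Pis1}), $d(F)$ is the least $D$ such that $\sum_i\|\sum_j c_{ij}f_j\|^2\le D^2\sum_j\|f_j\|^2$ for all $n$, all contractions $(c_{ij})$ on $\ell^2_n$, and all $f_1,\dots,f_n\in F$.
\end{itemize}

A space $Y$ has \emph{local unconditional structure} if there is $\lambda$ such that the inclusion of each finite-dimensional subspace into $Y$ factors, with constant $\lambda$, through a finite-dimensional space with a $1$-unconditional basis (see \cite[Chapter 17]{DJT}). This holds for $\ell^p(E)$ if $E$ is a Banach lattice or an $\mathcal L^r$-space. Only part (a) of the next theorem is needed for our main result. Part (b) extends the main theorem of \cite{Run2}, and its proof stays close to Runde's.

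\begin{theorem}\label{obstruction}
Let $E\neq\{0\}$ be a Banach space, and let $Y=\ell^p(E)$. Suppose that one of the following holds:
\begin{alphitems}
\item $p=2$ and $E$ is near-Hilbert;
\item $Y$ has local unconditional structure.
\end{alphitems}
Then $(\A)_\UF$ is not amenable for any non-zero closed ideal $\A$ of $\B(Y)$ and any free ultrafilter $\UF$ over $\N$. In particular, neither $\ell^\infty(\K(Y))$ nor $\B(Y)$ is amenable.
\end{theorem}

\begin{proof}
The last assertion follows from the first by (\ref{DR}) and passage to quotients. Assume that $(\A)_\UF$ is amenable.

We begin by choosing the subspaces $F_\nu$. In case (b), let all of them be the span of one unit vector $f$. In case (a), choose $F_\nu\neq\{0\}$ such that
\begin{equation}\label{stall}
d(M)\le2d(F_\nu)\qquad\text{whenever $M\subset Y$ and $0<\dim M\le N_\nu^2\dim F_\nu$}.
\end{equation}
This is possible. Otherwise, starting from a line, we would find for every $j$ a subspace $M_j$ with $\dim M_j\le N_\nu^{2j}$ and $d(M_j)\ge2^j$. But $Y$ is near-Hilbert, so $d(M)=O((\dim M)^\delta)$ for every $\delta>0$.

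Let $\epsilon\in(0,1)$, and apply Lemma \ref{extract}. Write $N$, $F$, and $\pi$ for $N_\nu$, $F_\nu$, and $\pi_\nu$. Let $M$ be the span of the spaces $yJ_\alpha F$, where $\alpha\le N$ and $y$ is one of the $y_l$ or $t_{g,l}$. Then $0<\dim M\le N^2\dim F$. The linear space
\[
\mathcal Y:=\{y\in\B(Y):yJ_\alpha F\subset M\text{ for all }\alpha\}
\]
is invariant under right multiplication by each $W_g$. Hence the identities in Lemma \ref{extract}(a) hold in $\B(Y)\otimes\mathcal Y$.

We shall construct a finite-dimensional Hilbert space $H$, finitely many linear maps $\Theta_k\colon\B(Y)\otimes\mathcal Y\to\B(\C^N\otimes H)$, and a functional $\omega$ on $\B(Y)$ with $\omega(\id_Y)=1$ and $|\omega(T)|\le\|T|_F\|$, such that:
\begin{items}
\item $\rank\Theta_k(x\otimes y)\le1$ and $\sum_k\|\Theta_k(x\otimes y)\|_1\le K\|x\|\|y\|$, where $K$ depends only on $Y$;
\item $\Theta_k(W_gx\otimes y)=\Theta_k(x\otimes y)(\pi(g)\otimes\id_H)$ and $\Theta_k(x\otimes yW_g)=(\pi(g)\otimes\id_H)\Theta_k(x\otimes y)$;
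\item $\sum_k\Tr\Theta_k(x\otimes y)=\frac1N\sum_\alpha\omega(Q_\alpha xyJ_\alpha)$.
\end{items}
Suppose that this has been done. Each $\Theta_k(\dd)$ has rank at most $m\le N/2$, so Lemmas \ref{gap} and \ref{extract} give
\[
1-\epsilon\le\sum_k\|\Theta_k(\dd)\|_1\le16\kappa^{-4}\sum_{g\in\Sigma}\sum_k\|\Theta_k([W_g,\dd])\|_1\le16\kappa^{-4}|\Sigma|K\epsilon.
\]
This is false for small $\epsilon$.

\emph{Construction in case} (a). Take $(c_{ij})$ and $f_j$ that are extremal up to a factor $2$ in the Lindenstrauss--Pe{\l}czy\'nski criterion for $F$, and put $h_i:=\sum_j c_{ij}f_j$ for $i=1,\dots,n$. After scaling, $\sum_i\|h_i\|^2=1$ and $\sum_j\|f_j\|^2\le4d(F)^{-2}$. For each operator $T$ from $F$ into a Hilbert space, we then have
\begin{equation}\label{witness}
\sum_i\|Th_i\|^2\le\sum_j\|Tf_j\|^2\le4d(F)^{-2}\|T\|^2.
\end{equation}
Choose $\phi_i\in Y^*$ with $\sum_i\|\phi_i\|^2=\sum_i\phi_i(h_i)=1$, and set $\omega(T):=\sum_i\phi_i(Th_i)$.

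By (\ref{stall}), there is a Euclidean norm $|\cdot|$ on $M$ with $\|v\|\le|v|\le2d(F)\|v\|$. Let $H:=\ell^2_n(M,|\cdot|)$. For $y\in\mathcal Y$ and $x\in\B(Y)$, define a vector in $\C^N\otimes H$ and a functional on that space by
\[
\hat y:=N^{-1/2}(yJ_\alpha h_i)_{\alpha,i}\qquad\text{and}\qquad\check x\big((v_{\alpha,i})_{\alpha,i}\big):=N^{-1/2}\sum_{\alpha,i}\phi_i(Q_\alpha xv_{\alpha,i}).
\]
The Cauchy--Schwarz inequality gives $\|\check x\|\le\|x\|$. Each $yJ_\alpha\colon F\to(M,|\cdot|)$ has norm at most $2d(F)\|y\|$. When we apply (\ref{witness}) to these operators, $d(F)$ cancels, and we get $\|\hat y\|\le4\|y\|$.

Use a single map, sending $x\otimes y$ to the operator $v\mapsto\check x(v)\hat y$. It satisfies (i) with $K=4$, and it satisfies (iii) because the trace of this operator is $\check x(\hat y)$. Property (ii) follows from
\begin{equation}\label{equivariance}
W_gJ_\beta=\sum_\alpha\pi(g)_{\beta\alpha}J_\alpha\qquad\text{and}\qquad Q_\alpha W_g=\sum_\beta\pi(g)_{\beta\alpha}Q_\beta.
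\end{equation}

\emph{Construction in case} (b). Choose $\phi\in Y^*$ with $\|\phi\|=\phi(f)=1$, and set $\omega(T):=\phi(Tf)$ and $H:=\C$. Factor the inclusion of $M$ as $BA$, with $\|A\|\|B\|\le\lambda$, through a space with a finite $1$-unconditional basis $(e_k)_k$. Define
\[
\Theta_k(x\otimes y):=\frac1N\big(e_k^*(AyJ_\alpha f)\,\phi(Q_\beta xBe_k)\big)_{\alpha,\beta}\in M_N.
\]
These matrices have rank at most one and satisfy (iii), and (ii) follows from (\ref{equivariance}).

For independent random signs $\sigma_\alpha,\sigma_\beta'$, put $f_\sigma:=\sum_\alpha\sigma_\alpha J_\alpha f$ and $\phi_{\sigma'}:=\sum_\beta\sigma_\beta'\phi Q_\beta$. Then $\|f_\sigma\|\|\phi_{\sigma'}\|=N$. Khintchine's inequality and unconditionality give
\[
\sum_k\|\Theta_k(x\otimes y)\|_1\le\frac3N\,\mathbb E\sum_k|e_k^*(Ayf_\sigma)|\,|\phi_{\sigma'}(xBe_k)|\le3\lambda\|x\|\|y\|.
\]
So (i) holds with $K=3\lambda$.
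\end{proof}

Together with Lemma \ref{selfsim}, this yields:

\begin{corollary}\label{sums}
Let $E$ be an infinite-dimensional $\ell^p$-sum of finite-dimensional spaces. If $E$ is near-Hilbert or has local unconditional structure, then neither $\B(E)$ nor $\ell^\infty(\K(E))$ is amenable.
\end{corollary}

\section{The threshold for amenability}

We can now prove our main result.

\begin{theorem}\label{main}
Let $p\in\{0\}\cup(1,\infty)$, and let $X\neq\{0\}$ be a Banach space. Then the following are equivalent:
\begin{items}
\item $\ell^p(X)$ is not near-Hilbert, i.e., $p\neq2$ or $X$ is not near-Hilbert;
\item $\B(\ell^p(E))$ is amenable for some non-zero closed subspace $E$ of $\ell^p(X)$;
\item $\ell^\infty(\K(\ell^p(E)))$ is amenable for some non-zero closed subspace $E$ of $\ell^p(X)$;
\item $\ell^p(X)$ has a non-zero closed subspace $E\cong\ell^p(E)$, isomorphic to an $\ell^p$-sum of finite-dimensional spaces, such that $\ell^\infty(\I,\B(E))$ and $\ell^\infty(\I,\K(E))$ are amenable for every index set $\I$.
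\end{items}
\end{theorem}

\begin{proof}
Clearly, (iv) implies (ii) and (iii). If (i) fails, then $p=2$ and every closed subspace of $\ell^2(X)$ is near-Hilbert, so (ii) and (iii) fail by Theorem \ref{obstruction}(a).

Suppose that (i) holds. We claim that $\ell^r$ is finitely representable in $\ell^p(X)$ for some $r\in[1,\infty)\setminus\{2\}$. If $p\neq0,2$, take $r=p$, and if $p=0$, take $r=1$. If $p=2$, then $X$ is infinite-dimensional. Let $s$ be the supremum of its types and $t$ the infimum of its cotypes. By the Maurey--Pisier theorem (\cite{MP}), $\ell^s$ and $\ell^t$ are finitely representable in $X$. If $s<2$, take $r=s$. If $s=2$, then $2<t<\infty$, and we take $r=t$.

Every finite-dimensional subspace of $\ell^p(L^r)$ is $2$-isomorphic to a subspace of $\ell^p(\ell^r_N)$ for some $N$. It is therefore $4$-isomorphic to a subspace of $\ell^p(\ell^p(X))=\ell^p(X)$. Taking the $\ell^p$-sum of these embeddings, we see that $E_{p,r}$ embeds isomorphically into $\ell^p(X)$. Now (iv) follows from Theorem \ref{examples}.
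\end{proof}

Since every infinite-dimensional closed subspace of $\ell^2$ is isomorphic to $\ell^2$, the case $X=\C$ gives:

\begin{corollary}
For $p\in(1,\infty)$, the space $\ell^p$ has an infinite-dimensional closed subspace $E$ with $\B(E)$ amenable if and only if $p\neq2$. In that case, $\B(E)$ and $\K(E)$ can be taken to be ultra-amenable. The space $c_0$ has such a subspace as well.
\end{corollary}

Daws and Runde asked whether the amenability of $\ell^\infty(\K(E))$ implies that of $\B(E)$ for sufficiently well-behaved $E$, and, more generally, whether the amenability of $\ell^\infty(\A)$ implies that of $\A^{**}$. Theorem \ref{converse} answers the first question affirmatively for $\ell^p$-sums of finite-dimensional spaces. Adding a Hilbert space summand changes the answer.

\begin{proposition}
Let $p\in(1,\infty)\setminus\{2\}$, and let $Y:=E_{p,p}\oplus_p\ell^2$. Then $\ell^\infty(\I,\K(Y))$ is amenable for every index set $\I$, but $\K(Y)^{**}=\B(Y)$ is not amenable.
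\end{proposition}

\begin{proof}
The space $Y$ is reflexive and has the approximation property, so $\K(Y)^{**}=\B(Y)$. It embeds isometrically into $\ell^p(L^p)$ and contains $E_{p,p}$ as a $1$-complemented subspace. Also, $\K(Y)$ has an approximate identity of contractive finite rank projections. The verification of the hypothesis of Lemma \ref{product} in the proof of Theorem \ref{examples} uses nothing else, so $\ell^\infty(\I,\K(Y))$ is amenable.

The space $E_{p,p}$ embeds into $\ell^p$. By Pitt's theorem for subspaces (\cite[Theorem 2.1.4]{AK}), all operators $\ell^2\to E_{p,p}$ are compact if $p<2$, and all operators $E_{p,p}\to\ell^2$ are compact if $p>2$. As $\ell^p$ is complemented in $E_{p,p}$, there are non-compact operators in the opposite direction.

Thus $\B(Y)/\K(Y)$ is triangular, and its off-diagonal corner is a non-zero complemented ideal with square zero. As in \cite[Proposition 1.3]{DR}, this rules out amenability, because a complemented ideal of an amenable algebra has a bounded approximate identity (\cite[Theorem 2.3.7]{Run1}).
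\end{proof}

\begin{remark}
We have not decided whether $\ell^\infty(\K(E))$ fails to be amenable for \emph{every} infinite-dimensional near-Hilbert space $E$. Theorem \ref{obstruction} and Corollary \ref{sums} prove this if $E\cong\ell^2(E)$ or if $E$ is an $\ell^2$-sum of finite-dimensional spaces. For other spaces, we have no substitute for the isometries $W_g$.
\end{remark}

\end{document}
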